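\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\H}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\E}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ext}{\operatorname{Ext}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\title{Equality in the Schwarz lemma for holomorphic maps between Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A holomorphic map between Teichm\"uller spaces does not increase distances. We show that equality at one generic pair of points forces equality everywhere. If $\T$ has dimension at least two, there is a dense $G_\delta$ set of pairs $(X,Y)$ with the following property: every holomorphic map from $\T$ to any finite-dimensional Teichm\"uller space which preserves the distance from $X$ to $Y$ is an isometric embedding, and hence comes from a branched covering of surfaces. The case of a one-dimensional target is the theorem that the Carath\'eodory and Teichm\"uller metrics differ. We also give explicit pairs with this property, lying on Teichm\"uller disks of square-tiled surfaces.
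\end{abstract}

\section{Introduction}
Let $\T=\T_{g,n}$ be the Teichm\"uller space of a surface of genus $g$ with $n$ punctures, and let $d$ be its Teichm\"uller metric. All Teichm\"uller spaces in this paper are finite-dimensional. By Royden's theorem \cite{Ro}, $d$ is the Kobayashi metric. So every holomorphic map $f$ from $\T$ to a Teichm\"uller space $\T'$ obeys a Schwarz lemma:
\begin{equation}\label{Schwarz}
d(f(X),f(Y))\le d(X,Y).
\end{equation}

The classical Schwarz lemma has a second half: a self-map of the upper half-plane $\H$ which preserves one nonzero distance is an isometry. For Teichm\"uller space, equality in \eqref{Schwarz} has been studied when the target is $\H=\T_{1,1}$. It can then be attained exactly when the Carath\'eodory distance from $X$ to $Y$ is $d(X,Y)$. Markovic \cite{Mar} found pairs for which this fails. Gekhtman and Markovic \cite{GM} showed that it fails almost everywhere when $\dim_\C\T\ge2$, and they began the classification of the exceptions.

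Here we treat all targets at once. Call a pair of distinct points $X,Y\in\T$ {\em rigid} if every holomorphic map from $\T$ to any Teichm\"uller space which attains equality in \eqref{Schwarz} is an isometric embedding.

\begin{Theorem}[\bf Main Result]\label{Main}
If $\dim_\C\T\ge2$, the rigid pairs form a dense $G_\delta$ subset of $\T\times\T$. A holomorphic map which preserves the distance of one rigid pair is a covering construction.
\end{Theorem}

Note the order of the quantifiers: the pair is chosen before the map and before the target. The map is not assumed to be equivariant, proper or injective.

\begin{Corollary}\label{Cor}
Let $(X,Y)$ be a rigid pair in $\T$, where $\dim_\C\T\ge2$.
\begin{enumerate}
\item[(a)] Inequality \eqref{Schwarz} is strict for every holomorphic map to a Teichm\"uller space of smaller dimension.
\item[(b)] A holomorphic self-map of $\T$ which preserves $d(X,Y)$ is induced by a mapping class.
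\end{enumerate}
\end{Corollary}

\subsection{Covering constructions}
We always identify the source spaces $\T_{1,2}$ and $\T_{2,0}$ with $\T_{0,5}$ and $\T_{0,6}$. Let $h:S'\to S$ be a branched covering of closed surfaces with marked points. Suppose that the branch values are marked, that marked points map to marked points, and that every unramified preimage of a marked point is marked. Pulling back complex structures by $h$ defines a holomorphic isometric embedding $\T\to\T'$, called a {\em covering construction}. Benirschke and Serv\'an proved the converse.

\begin{Theorem}\label{BS}\cite{BS}
If $\dim_\C\T\ge2$, every holomorphic isometric embedding $\T\to\T'$ is a covering construction.
\end{Theorem}

This gives the second sentence of Theorem \ref{Main}. Our task is to prove the first.

\subsection{Rigid and non-rigid disks}
Rigidity of $(X,Y)$ depends only on the Teichm\"uller disk $\tau^\phi$ through $X$ and $Y$, so we also speak of {\em rigid quadratic differentials} $\phi$. Some differentials are not rigid. Kra \cite{Kr} showed that $\tau^\phi$ is a holomorphic retract of $\T$ if the zeros of $\phi$ away from the punctures have even order. Also, if $\phi$ has no pole at some puncture, the map forgetting that puncture is isometric on $\tau^\phi$.

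Hermitian symmetric spaces behave in the opposite way to Teichm\"uller spaces. By Lempert's theorem \cite{Le}, any two points of a bounded convex domain lie on a holomorphic retract isomorphic to $\H$. In dimension at least two, such a domain has no rigid pairs at all.

We deduce Theorem \ref{Main} from an explicit statement. In Section \ref{SPREAD} we define {\em collapsible} differentials. These are Jenkins-Strebel differentials with $\dim_\C\T$ cylinders, each of which can be flattened so that exactly two singularities collide. Examples on every surface are given in the Appendix.

\begin{Theorem}\label{Explicit}
Every square-tiled collapsible differential is rigid.
\end{Theorem}

{\em Remark:} Genericity in Theorem \ref{Main} is in the sense of Baire. We expect the rigid pairs to have full measure as well, but we do not prove this.

\subsection{Earlier work}
Gekhtman and Markovic conjectured that Kra's disks are the only retracts, and proved this in dimension two \cite{GM}. Lin and Su \cite{LS} treated $\T_{2,0}$. Apisa, Aygun, Novikov and Zimmer \cite{AANZ} proved the conjecture in genus zero, in genus one up to one possible family, and almost everywhere in all but a few families of strata. For surfaces of infinite type, see \cite{LM}. These results concern the target $\H$. The theorems of Royden \cite{Ro} and of Benirschke and Serv\'an \cite{BS} allow other targets, but assume that the map is isometric everywhere.

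Two ideas from this literature are basic below. Composing a map with large multi-twists to make it linear on a polyplane is the method of \cite{Mar,Ge,GM}. Exploiting the logarithm which appears when a cylinder collapses is due to Markovic \cite{Mar}. We use it in the form found in \cite{AANZ}, which relies on Benirschke's log periods \cite{Be}: a holomorphic identity valid on a non-analytic hypersurface is valid identically.

\subsection{Outline}
Suppose that $f\circ\tau^\phi=\tau^\psi$, with $\phi$ collapsible. Assume first that $\psi$ is also Jenkins-Strebel. In Section \ref{LIN} we use extremal length to find a limit $g$ of twists of $f$ which maps the polyplane of $\phi$ linearly into that of $\psi$. So $g$ is given by a linear map on a subspace of period coordinates.

In Sections \ref{COL} and \ref{SPREAD} we collapse the cylinders of $\phi$ one at a time. Each collapse lets us add a vector to the subspace, until it is everything. It follows that $g$ is an isometric embedding.

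In Section \ref{MAIN} we return from $g$ to $f$. The horocycle flow shows that $\psi$ is indeed Jenkins-Strebel. Then the boundary uniqueness theorem for bounded holomorphic functions shows that $f$ is itself a covering construction. Finally, the work of Eskin, Mirzakhani and Mohammadi gives density of the rigid disks.

\section{Disks, polyplanes and extremal length}
In this section we fix notation and collect the tools we need.

\subsection{Teichm\"uller disks}
Let $p:\Q(\T)\to\T$ be the bundle of nonzero integrable holomorphic quadratic differentials. For $\lambda\in\H$, let $\lambda\cdot\phi$ be the result of applying $x+iy\mapsto x+\lambda y$ to the flat charts of $\phi$. Put $\tau^\phi(\lambda)=p(\lambda\cdot\phi)$. The horocycle flow is $u_s\phi=(i+s)\cdot\phi$. We give $\H$ curvature $-4$, so that $\tau^\phi$ is isometric.

We use two facts from \cite{Ro,EKK}.
\begin{itemize}
\item A holomorphic map $\H\to\T$ which preserves one nonzero distance, or the length of one nonzero vector, is $\tau^\psi$ for a unique $\psi$ of unit area.
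\item A holomorphic map from the unit disk to $\T$ lifts to a holomorphic family of Beltrami coefficients $\mu_\zeta$ with $\mu_0=0$.
\end{itemize}
The covector $\phi/\|\phi\|$ and the unit vector $[\bar\phi/|\phi|]$ determine each other by the condition that their pairing is $1$. Hence, if $f:\T\to\T'$ is holomorphic and $f(p(\phi))=p(\psi)$, then
\begin{equation}\label{Dual}
f\circ\tau^\phi=\tau^\psi\quad\Longleftrightarrow\quad df^*\frac{\psi}{\|\psi\|}=\frac{\phi}{\|\phi\|}.
\end{equation}
By \eqref{Schwarz}, a sequence of holomorphic maps $\T\to\T'$ which is bounded at one point has a convergent subsequence.

A {\em singularity} of $\phi$ is a zero or a puncture. Let $H(\phi)$ be the anti-invariant part of the real first cohomology of the holonomy double cover, relative to the preimage of the singularities. The class $[\phi]\in H(\phi)_\C$ of $\sqrt\phi$ gives local coordinates on the stratum of $\phi$. In these coordinates $\mathrm{GL}_2^+(\R)$ acts through its action on $\C$. We call $\phi$ {\em square-tiled} if a positive multiple of $[\phi]$ has all its periods in $\mathbb Q+i\mathbb Q$.

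The {\em principal stratum} consists of the differentials with simple zeros and a pole at every puncture. It is open, dense and connected, and on it $\dim_\R H(\phi)=2\dim_\C\T$.

We will twice need the following observation.

\begin{Lemma}\label{Lift}
Let $\Theta:U\to W$ be a proper injective holomorphic map of complex manifolds. Let $g:D\to W$ be holomorphic, with $D$ a connected manifold. If $g$ sends a nonempty open set, or a maximal totally real submanifold, into $\Theta(U)$, then $g=\Theta\circ\tilde g$ with $\tilde g$ holomorphic.
\end{Lemma}
{\em Proof:} By Remmert's theorem $\Theta(U)$ is analytic, so its preimage is all of $D$. The map $\Theta^{-1}\circ g$ is continuous and has analytic graph, so it is holomorphic. \qed

\subsection{Polyplanes}
Let $\phi$ be a Jenkins-Strebel differential whose cylinders have core curves $\gamma_1,\dots,\gamma_m$ and moduli $M_1,\dots,M_m$. For $\lambda\in\H^m$, let $\lambda\cdot\phi$ be obtained by applying $\lambda_j$ to the $j$th cylinder. The {\em polyplane} of $\phi$ is $\E^\phi(\lambda)=p(\lambda\cdot\phi)$. With $\one=(1,\dots,1)$, we have $\E^\phi(z\one)=\tau^\phi(z)$. There are linearly independent classes $\eta_j\in H(\phi)$, vanishing on all core curves, such that
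\[
[\lambda\cdot\phi]=\Re[\phi]+\sum_j\lambda_j\eta_j .
\]
Adding $1/M_j$ to $\lambda_j$ changes $\E^\phi(\lambda)$ by the Dehn twist about $\gamma_j$. By \cite[Theorem 3.3]{GM} and its proof, $\E^\phi$ is holomorphic and injective, and it is proper on the set where all $\Im\lambda_j\ge1$.

\begin{Lemma}\label{Proper}
Let $N_\varepsilon\subset\T$ be the set where every $\gamma_j$ has extremal length less than $\varepsilon$. For small $\varepsilon$, the map $\E^\phi:(\E^\phi)^{-1}(N_\varepsilon)\to N_\varepsilon$ is proper.
\end{Lemma}
{\em Proof:} It suffices to bound the extremal length of $\gamma_j$ from below when $\Im\lambda_j<1$. Take the flat metric of $\lambda\cdot\phi$ on the union of the $j$th cylinder and the $1$-neighborhood of the critical graph, and take zero elsewhere. Its area is bounded independently of $\lambda$. A curve homotopic to $\gamma_j$ which stays in this set is at least as long as the circumference of the cylinder. One which leaves the set must also meet the critical graph, so it has length at least $1$. \qed

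\begin{Lemma}\label{Asym}
Let $\phi$ and $\psi$ be Jenkins-Strebel differentials with the same core curves and heights. If $d(\tau^\phi(iR),\tau^\psi(iR))\to0$ as $R\to\infty$, then $\psi=(i\one+t)\cdot\phi$ for some $t\in\R^m$.
\end{Lemma}
{\em Proof:} The extremal length of $\gamma_j$ on $\tau^\phi(iR)$ is asymptotic to $1/(RM_j)$. So the two differentials have the same moduli, and therefore the same circumferences. Each ray converges to the marked noded surface obtained by attaching half-infinite cylinders to the critical graph \cite{Mas}, and the two limits agree. By Strebel's uniqueness theorem for prescribed circumferences \cite[\S23]{St}, the marked metric critical graphs agree. Only the twists can differ. \qed

\subsection{Extremal length}
\begin{Lemma}\label{EL}
Let $F$ be a nonzero measured foliation, and put $y(Y)=1/\Ext_Y(F)$.
\begin{enumerate}
\item[(a)] $|\log y(Y)-\log y(Z)|\le2d(Y,Z)$. If $\sigma:\H\to\T$ is holomorphic and $y\circ\sigma=\Im$, then $\sigma=\tau^\psi$, where $\psi$ has unit area and horizontal foliation $F$.
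\item[(b)] The function $y$ is plurisuperharmonic.
\item[(c)] There is a universal $C$ such that, for every holomorphic map $\sigma$ from the unit disk to $\T$ and all $|\zeta|\le\frac12$,
\[
y(\sigma(\zeta))+y(\sigma(-\zeta))\le(2+C|\zeta|^2)\,y(\sigma(0)).
\]
\end{enumerate}
\end{Lemma}
{\em Proof:} Part (a) is Kerckhoff's inequality and its equality case \cite{Ke}. Part (b) is due to Miyachi \cite{Miy}.

For (c), let $\psi$ be the differential on $\sigma(0)$ with horizontal foliation $F$, and let $G$ be its vertical foliation. Then $i(F,G)=\|\psi\|=1/y(\sigma(0))$. Lift $\sigma$ to $\mu_\zeta$, written in flat coordinates for $\psi$. Minsky's inequality $i(F,G)^2\le\Ext(F)\Ext(G)$ \cite{Min} and the Dirichlet principle for $G$ \cite{Ga} give
\[
y(\sigma(\zeta))\le\frac{\Ext_{\sigma(\zeta)}(G)}{\|\psi\|^2}\le\frac1{\|\psi\|^2}\int\frac{|1-\mu_\zeta|^2}{1-|\mu_\zeta|^2}\,|\psi| .
\]
The integrand is $1-2\Re\mu_\zeta+O(|\mu_\zeta|^2)$. By the Schwarz lemma, $\|\mu_\zeta\|_\infty\le|\zeta|$ and $\|\mu_\zeta+\mu_{-\zeta}\|_\infty\le2|\zeta|^2$. Add the inequalities for $\zeta$ and $-\zeta$. \qed

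\section{Linearity on polyplanes}\label{LIN}
In this section we extend the criterion \cite[Theorem 4.1]{GM} from the target $\H$ to all targets.

Let $\phi\in\Q(\T)$ and $\psi\in\Q(\T')$ be unit-area Jenkins-Strebel differentials with $m$ and $m'$ cylinders. Choose $s_k\to\infty$ so that $s_kM\to0$ modulo $1$ for the modulus $M$ of every cylinder of $\phi$ or $\psi$. This is possible by Dirichlet's theorem. Let $\alpha_k$ and $\beta_k$ be the multi-twists about the core curves of $\phi$ and $\psi$ whose exponents are the integers nearest to the numbers $s_kM$.

\begin{Proposition}\label{Linear}
Let $f:\T\to\T'$ be holomorphic, with $f\circ\tau^\phi=\tau^\psi$. A subsequence of $\beta_k^{-1}\circ f\circ\alpha_k$ converges to a holomorphic map $g$ such that
\begin{equation}\label{Lin}
g(\E^\phi(\lambda))=\E^\psi(A\lambda),\qquad\lambda\in\H^m,
\end{equation}
where $A$ is a matrix with nonnegative real entries and $A\one=\one$.
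\end{Proposition}
{\em Proof:} We have $\alpha_k\E^\phi(\lambda)=\E^\phi(\lambda+s_k\one+o(1))$, and likewise for $\beta_k$. So a subsequential limit $g$ exists, and $g\circ\tau^\phi=\tau^\psi$. Let $y$ be the function of Lemma \ref{EL} for the horizontal foliation of $\psi$. It is invariant under $\beta_k$, and $y(\tau^\psi(z))=\Im z$.

{\bf Step 1: the defect is integrable along horocycles.} For $t\in\R^m\setminus\{0\}$, with sup norm $|t|$, put
\[
\sigma_t(z)=f(\E^\phi(z\one+t)),\qquad D_t(z)=y(\sigma_t(z))-\Im z .
\]
The function $D_t$ is superharmonic. Since $f\circ\E^\phi$ is nonexpanding, $d(\sigma_t(z),\tau^\psi(z))\to0$ as $\Im z\to\infty$. By Lemma \ref{EL}(a),
\[
y(\sigma_t(z))\ge\frac{\Im z}{R}\,y(\sigma_t(\Re z+iR))\longrightarrow\Im z\qquad(R\to\infty).
\]
Thus $D_t\ge0$. Apply Lemma \ref{EL}(c) to the disk $\zeta\mapsto f(\E^\phi(z\one+\zeta\,(\Im z)\,t/|t|))$ at $\zeta=|t|/\Im z$. This gives
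\[
D_t(z)\le D_t(z)+D_{-t}(z)\le\frac{C|t|^2}{\Im z}\qquad\text{for }\Im z\ge2|t|.
\]
A nonnegative superharmonic function dominates the Poisson integral of its values on a horizontal line. So for $b>0$ and large $R$,
\[
\frac1\pi\int_\R\frac{R^2}{x^2+R^2}\,D_t(x+ib)\,dx\le R\,D_t(i(b+R))\le C|t|^2 .
\]
Letting $R\to\infty$ shows that $D_t$ is integrable on the line $\Im z=b$. Since $\log y\circ\sigma_t$ is Lipschitz on that line, $D_t(x+ib)\to0$ as $x\to\infty$. Passing to the limit $g$, we obtain
\[
y\bigl(g(\E^\phi(z\one+t))\bigr)=\Im z\qquad\text{for all }z\in\H,\ t\in\R^m .
\]

{\bf Step 2: twists go to twists.} By Lemma \ref{EL}(a), $z\mapsto g(\E^\phi(z\one+t))$ is the Teichm\"uller disk of a differential with the same core curves and heights as $\psi$. Its distance from $\tau^\psi(z)$ tends to $0$ as $\Im z\to\infty$. Lemma \ref{Asym} gives a map $\chi:\R^m\to\R^{m'}$ with
\[
g(\E^\phi(z\one+t))=\E^\psi(z\one+\chi(t)).
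\]
Since $\E^\psi$ is injective, $\chi(s\one)=s\one$ for real $s$.

{\bf Step 3: $\chi$ is linear.} Fix $r>0$, and let $B_R\subset\H^m$ be the Kobayashi ball of radius $r$ about $iR\one$. For large $R$, the map $g\circ\E^\phi$ sends $B_R$ into the set $N_\varepsilon$ of Lemma \ref{Proper} for $\psi$. By Lemma \ref{Lift}, it equals $\E^\psi\circ\Phi_R$ there, with $\Phi_R:B_R\to\H^{m'}$ holomorphic. Moreover $\Phi_R(iR\one+t)=iR\one+\chi(t)$.

The maps $\lambda\mapsto\Phi_R(R\lambda)/R$ on $B_1$ send $i\one$ to $i\one$. So their second derivatives near $i\one$ are bounded independently of $R$. Hence the second derivative of $\chi$ at any fixed $t$ is $O(1/R)$, and so it vanishes. Therefore $\chi$ is a matrix $A$ with $A\one=\one$, and $\Phi_R=A$. As $r$ is arbitrary, $A$ maps $\H^m$ into $\H^{m'}$, so its entries are nonnegative. The identity theorem gives \eqref{Lin}. \qed

\section{Collapsing cylinders}\label{COL}
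Period coordinates acquire logarithmic singularities where zeros collide. In this section we describe them for a linear family in an arbitrary stratum. The result will be applied in both the source and the target.

Let $\psi_b$, for small $b>0$, be a path of Jenkins-Strebel differentials along which only the heights of the cylinders change. Suppose $\psi_b$ converges in $\Q(\T)$ to $\psi_0$ as $b\to0$. Write $H=H(\psi_b)$. Suppose we are given a real vector space $V$, a linear map $L:V\to H$, a linear form $a$ on $V$, and vectors $v_0\in V_\C$ and $e\in V$, with
\[
a(v_0)=0,\qquad a(e)=1,\qquad[\psi_b]=L(v_0+ibe).
\]
We write points of $V_\C$ as $v=v_0+ae+w$, with $a\in\C$ and $w\in(\ker a)_\C$. We assume the following genericity condition.
\begin{enumerate}
\item[(G)] If the period of $Lv_0$ on an integral relative cycle is zero, then the period of $Lv$ on that cycle is a real multiple of $a(v)$, as a function of $v$.
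\end{enumerate}

\begin{Lemma}\label{Collision}
There are an integer $N\ge1$, a real class $\rho\in H$, and a holomorphic map $\Psi(t,w,\sigma)$ into $\Q(\T)$, defined near the origin with $\Psi(0)=\psi_0$, with the following property. For small $b$ and $(a,w,s)$ near $(ib,0,0)$,
\[
\Psi\Bigl(a^{1/N},\,w,\,s+\frac{a\log a}{2\pi i}\Bigr)
\]
is the differential near $\psi_b$, in the same stratum, with periods $L(v_0+ae+w)+s\rho$.

Suppose that $\psi_b$ is in the principal stratum, and that the only singularities which collide are the two endpoints of a shrinking saddle connection $\delta$. Then $\rho$ is a nonzero multiple of intersection with the closed curve lying over $\delta$.
\end{Lemma}
{\em Proof:} {\bf Step 1: coordinates near $\psi_0$.} Let $c$ be a singularity of $\psi_0$, of order $k=k_c$. By \cite[Proposition 3.1]{HM}, each differential near $\psi_0$ has a canonical chart $z$ on a small disk $U_c$ about $c$, depending holomorphically on the differential, in which it equals $P_c(z)\,dz^2$. Here
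\[
P_c=z^k+p_{k-2}z^{k-2}+\dots+p_0\qquad\text{or}\qquad P_c=z^k+p_{k-1}z^{k-1}+\dots+p_{-1}z^{-1}.
\]
The second form is used when $c$ is a puncture, placed at $z=0$. It follows from the first by passing to a double cover.

Choose a small convex polygon about $c$ in each $U_c$, and triangulate the complement of the polygons by geodesics joining their vertices. On nearby surfaces, keep the $z$-coordinates of the vertices fixed. The triangulation persists. Let $\Theta$ record the coefficients of all the $P_c$ and the holonomy vectors of all edges. This map is holomorphic. It is injective, because these data determine the polygons and the triangles. After shrinking its domain, it is a proper map to a ball about $\Theta(\psi_0)$.

{\bf Step 2: the periods inside $U_c$ are real multiples of $a$.} On $\psi_b$, the disk $U_c$ retracts onto a tree of saddle connections whose lengths tend to $0$. The core curves have fixed lengths, so only a bounded number of their arcs in $U_c$ come near the tree. Each such arc meets an edge of the tree at most twice, since geodesics are unique in $U_c$, or in its double cover branched at the puncture. So the edges cross a bounded number of cylinders.

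If we restore the heights of the cylinders to fixed values, the edges therefore become paths of bounded length. Hence they represent only finitely many relative homology classes. Some fixed collection of classes occurs along a sequence $b\to0$, and these classes have period zero on $Lv_0$. The claim follows from (G).

{\bf Step 3: the $P_c$ vary by scaling.} Let $\psi(v)$ be the differential with periods $Lv$, for $v$ near the path and $b$ small. Put $\omega=a^{2/(k+2)}$ and $\widehat P(z)=\omega^{-k}P_c(\omega z)$. By Step 2, the periods of $\widehat P\,dz^2$ do not depend on $v$. We claim that $\widehat P$ itself does not.

Let $\dot P$ be a derivative of $\widehat P$ with respect to $v$. The form $\dot P\,dz/\sqrt{\widehat P}$ has zero relative periods. So it has an anti-invariant primitive $G$ which vanishes at the singularities. Comparing orders of vanishing shows that $G/\sqrt{\widehat P}$ is an entire function, and that it vanishes at the puncture if there is one. By the form of $P_c$, this function tends to $0$ at infinity in the first case and is $O(\log|z|)$ in the second. So it is zero, and $\dot P=0$.

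Let $\zeta$ be a vertex of the polygon in $U_c$, and let $\omega z_0$ be a singularity in $U_c$. Expanding $\sqrt{\widehat P}$ at infinity gives
\begin{equation}\label{Log}
\int_{\omega z_0}^{\zeta}\sqrt{P_c}\,dz=a\int_{z_0}^{\zeta/\omega}\sqrt{\widehat P}\,dz=(\text{holomorphic in }a^{1/N})-\kappa_c\,\frac{a\log a}{2\pi i},
\end{equation}
where $N$ is any common multiple of the numbers $k_c+2$. Here $\kappa_c=0$ if $k$ is odd. If $k$ is even, then
\[
\kappa_c=\frac{2}{(k+2)\,a}\oint_{\partial U_c}\sqrt{P_c}\,dz,
\]
with the branch of the square root used at $\zeta$. By Step 2, $\kappa_c$ is a real constant.

{\bf Step 4: removing the logarithm.} For even $k_c$, the vector field $\kappa_cP_c^{-1/2}\,\partial/\partial z$ is well defined near $\partial U_c$, for every differential near $\psi_0$. Cut out these disks and glue them back using the complex time $\sigma$ flows of these fields. This defines a holomorphic local flow $R_\sigma$ on $\Q(\T)$, which preserves the $P_c$ and the strata. With the appropriate sign, it adds $\kappa_c\sigma$ to the holonomy of a path each time the path leaves $U_c$, and subtracts $\kappa_c\sigma$ each time it enters. On the stratum of $\psi_b$, it therefore adds $\sigma\rho$ to the periods, for a real class $\rho$.

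The holonomy of an edge of the triangulation of $\psi(v)$ is a period, which is affine in $(a,w)$, corrected by two integrals of the form \eqref{Log}. So applying $R_{-a\log a/2\pi i}$ cancels the logarithms. That is,
\[
\Theta\bigl(R_{-a\log a/2\pi i}\,\psi(v)\bigr)=\theta(a^{1/N},w),
\]
where $\theta$ is holomorphic near the origin. Letting $b\to0$ along the path gives $\theta(0)=\Theta(\psi_0)$. By Lemma \ref{Lift}, $\theta=\Theta\circ\Psi_0$ with $\Psi_0$ holomorphic. Put $\Psi(t,w,\sigma)=R_\sigma\Psi_0(t,w)$.

In the situation of the last assertion, only one $k_c$ is even. The period of $\partial U_c$ is twice that of $\delta$ up to sign, so $\kappa_c\neq0$. The anti-invariant lift of $\partial U_c$ is homologous to twice the curve over $\delta$, up to sign. This identifies $\rho$. \qed

\section{From one polyplane to the whole space}\label{SPREAD}
Let $m=\dim_\C\T\ge2$. A Jenkins-Strebel differential in the principal stratum is {\em collapsible} if it has $m$ cylinders and each cylinder can be sheared so that:
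\begin{enumerate}
\item[(i)] there is a bound on the number of times a vertical segment can cross the cylinder in succession;
\item[(ii)] the closure of the cylinder contains exactly one vertical saddle connection $\delta$. It crosses the cylinder once, and it joins a zero to a different singularity.
\end{enumerate}
Collapsibility is invariant under $\H^m$. It also survives a small real change of periods. Indeed, the other vertical separatrices leave the cylinder after finitely many crossings without meeting a singularity, and this persists if we shear to keep $\delta$ vertical.

Now let the height of the sheared cylinder tend to $0$. Its vertical leaves shrink to points. By (i) and (ii), the quotient is a flat surface of the same topological type, on which only the endpoints of $\delta$ have merged. At most one of these is a puncture. So the path converges in $\Q(\T)$.

\begin{Proposition}\label{Isom}
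Let $\phi$ be collapsible and $\psi$ Jenkins-Strebel, both of unit area. A holomorphic map $g:\T\to\T'$ satisfying the conclusion of Proposition \ref{Linear} is an isometric embedding.
\end{Proposition}
{\em Proof:} Write $\phi_v$ and $\psi_{v'}$ for the differentials with periods $v$ and $v'$ in the two strata. Let $\eta_j$ and $\eta_l'$ be the twist classes of $\phi$ and $\psi$. Consider subspaces $V\subset H(\phi)$ containing $\Re[\phi]$ and all the $\eta_j$, together with real linear maps $\Lambda:V\to H(\psi)$, such that
\[
\Lambda\Re[\phi]=\Re[\psi],\qquad\Lambda\eta_j=\sum_lA_{lj}\eta'_l,
\]
and
\begin{equation}\label{Rel}
g(p(\phi_v))=p(\psi_{\Lambda v})
\end{equation}
for $v\in V_\C$ near $[\phi]$. By \eqref{Lin}, the span of $\Re[\phi]$ and the $\eta_j$ is such a subspace, because scaling a differential does not change its underlying surface. Choose $(V,\Lambda)$ with $V$ maximal.

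{\bf Step 1: $V=H(\phi)$.} Fix $j$. Let $a$ be the period of the saddle connection $\delta$ of the $j$th cylinder, signed so that $a(\eta_j)>0$. For small $\xi\in V$, the differentials with periods $[\phi]+\xi$ and $[\psi]+\Lambda\xi$ are Jenkins-Strebel with the same twist classes as before. So both sides of \eqref{Rel} continue analytically to a neighborhood in $V_\C$ of
\[
\Bigl\{\Re[\phi]+\xi+\sum_l\lambda_l\eta_l:\ \lambda\in\H^m\Bigr\},
\]
and \eqref{Rel} holds there.

Within this set, shear the $j$th cylinder until $\delta$ is vertical, and then collapse it. The collapse is a path $v_0+ibe$, with $e=\eta_j/a(\eta_j)$ and $a(v_0)=0$. It converges in $\Q(\T)$. Along the corresponding path in the target only the heights change, and they converge. The underlying surfaces converge by \eqref{Rel}. So the target differentials converge as well \cite{HM}. Their limit is nonzero, because the flat lengths of the core curves are constant.

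As $\xi$ varies, $\Re v_0$ fills an open subset of $V\cap\ker a$. There are only countably many integral cycles. We can therefore choose $\xi$ so that (G) holds both for the inclusion $V\subset H(\phi)$ and for $\Lambda$.

Lemma \ref{Collision} now gives $(\Psi,\rho)$ in the source and $(\Psi',\rho')$ in the target, with a common $N$. In a chart on $\T'$, put
\[
\Delta(t,w,\sigma)=g\bigl(p\Psi(t,w,\sigma)\bigr)-p\Psi'(t,w,\sigma).
\]
This map is holomorphic near the origin. By \eqref{Rel}, it vanishes on an open piece of the hypersurface $\sigma=Nt^N\log t/2\pi i$ which reaches toward $t=0$. Continue around $t=0$. For any $K$ and all sufficiently small $t\ne0$, we find that $\Delta(t,w,\cdot)$ vanishes at the $K$ points
\[
Nt^N\Bigl(\frac{\log t}{2\pi i}+l\Bigr),\qquad l=1,\dots,K.
\]
These points tend to $0$ with $t$. Suppose a component of $\Delta$ is not identically zero, and divide it by the largest possible power of $t$. For suitable $w$, its restriction to $t=0$ then vanishes to finite order at $\sigma=0$. For large $K$ this contradicts Hurwitz's theorem. So $\Delta\equiv0$.

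This says that $g(p(\phi_{v+s\rho}))=p(\psi_{\Lambda v+s\rho'})$ for $v$ near the path and small $s\in\C$. Continuing back along the path, the same identity holds for $v$ near $[\phi]$. If $\rho\notin V$, we could enlarge $V$ by setting $\Lambda\rho=\rho'$. So $\rho\in V$.

By Lemma \ref{Collision}, $\rho$ is nonzero on $\gamma_j$ and zero on the other core curves. We obtain one such class for each $j$. Together with the $\eta_j$, which vanish on every core curve, they form $2m$ independent elements of $V$. Thus $V=H(\phi)$.

{\bf Step 2: continuation to all of $\Q(\T)$.} Let $\mathcal I\subset\Q(\T)$ be the closed set of $q$ for which $g\circ\tau^q$ is a Teichm\"uller disk. For $q\in\mathcal I$, define $q^*$ by $g\circ\tau^q=\tau^{q^*}$ and $\|q^*\|=\|q\|$. The map $q\mapsto q^*$ is continuous.

Suppose \eqref{Rel} holds on a connected open set of periods, for a real linear $\Lambda$. Then $\Lambda$ commutes with $\mathrm{GL}_2^+(\R)$, so $g\circ\tau^{\phi_v}=\tau^{\psi_{\Lambda v}}$ on this set. By \eqref{Dual}, $df^*$ being replaced by $dg^*$, we have $dg^*\psi_{\Lambda v}=c(v)\phi_v$ with $c(v)=\|\psi_{\Lambda v}\|/\|\phi_v\|$. The function $c$ is holomorphic and positive, hence constant. In particular, near $\phi$ we have $(\phi_v)^*=\psi_{\Lambda v}$.

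Let $\mathcal S$ be the stratum of $\psi$. Let $U$ be the set of points of the principal stratum near which $q\mapsto q^*$ is defined, takes values in $\mathcal S$, and is given by a real linear map of period spaces. It is open and contains $\phi$.

We claim that if $q_1\in\overline U$ is in the principal stratum and $q_1^*\in\mathcal S$, then $q_1\in U$. Choose convex period charts $O\ni q_1$ and $O'\ni q_1^*$ so that the points $q^*\in\mathcal S$ with $q\in\mathcal I\cap O$ stay in a compact subset of $O'$. Let $\Lambda_1$ be the linear map at some point of $U\cap O$. By analytic continuation and the argument above, $q\mapsto q^*$ is given by $\Lambda_1$ on the convex open set $O\cap\Lambda_1^{-1}(O')$. By the choice of $O$, this set is also closed in $O$. So it equals $O$, proving the claim.

The cotangent bundle of $\T'$ is Stein. So it carries a holomorphic function $J$ which vanishes on the analytic set $\overline{\mathcal S}\setminus\mathcal S$ and satisfies $J(\psi)\ne0$. Define a function on the principal stratum to be $J(q^*)$ on $U$ and $0$ elsewhere. By the claim it is continuous, and it is holomorphic where it is nonzero. By Rad\'o's theorem it is holomorphic. It is not identically zero, so $U$ is dense. Hence $\mathcal I=\Q(\T)$, and $g$ is isometric. \qed

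\section{Proof of the main theorem}\label{MAIN}
Let $\phi$ be square-tiled and collapsible, and let $f:\T\to\T'$ be holomorphic with $f\circ\tau^\phi=\tau^\psi$. We take $\phi$ and $\psi$ to have unit area. The first two subsections prove Theorem \ref{Explicit}.

\subsection{The image disk}
\begin{Proposition}\label{Image}
There is a covering construction $\iota$ with $\iota\circ\tau^\phi=\tau^\psi$.
\end{Proposition}
{\em Proof:} By Propositions \ref{Linear} and \ref{Isom} and Theorem \ref{BS}, it suffices to show that $\psi$ is Jenkins-Strebel. Let $Z$ be the closure of its horocycle orbit in its stratum over moduli space.

Let $\psi_1\in Z$ be Jenkins-Strebel. The horocycle orbit of $\phi$ is closed in moduli space. So a limit of maps $\beta\circ f\circ\alpha$, with $\alpha$ and $\beta$ mapping classes, sends $\tau^{u_s\phi}$ to $\tau^{\psi_1}$ for some $s$. The three results just cited show that $\psi_1$ is a branched cover of $u_s\phi$, rescaled to unit area. Hence the horizontal saddle connections of all Jenkins-Strebel differentials in $Z$ have lengths in one countable set $\mathcal L$.

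By Smillie and Weiss \cite{SW}, building on \cite{MW}, $Z$ does contain a Jenkins-Strebel differential $\psi_1$. Let $x=(x_1,\dots,x_r)$ be the lengths of its horizontal saddle connections. Choose $0<\varepsilon<\min x_l$ so that none of the numbers $x_l\pm\varepsilon$ lies in $\mathcal L$.

Suppose $\psi$ is not Jenkins-Strebel, and let $\psi^k\to\psi_1$ be points of its horocycle orbit. The $r$ saddle connections persist on $\psi^k$, with holonomies $x^k+iy^k\to x$ in $\C^r$. We have $y^k\ne0$, since otherwise $\psi^k$ would be Jenkins-Strebel. Apply $u_s$ with $s=\varepsilon/|y^k|$, using the sup norm. Along a subsequence, the holonomies now converge to a positive real vector $x+\varepsilon y$ with $|y|=1$.

The complementary annuli keep their areas, and their boundaries become horizontal. So, modulo Dehn twists, a further subsequence of them converges to flat cylinders. We obtain a Jenkins-Strebel differential in $Z$ whose horizontal saddle connections have lengths $x+\varepsilon y$. One of these is $x_l\pm\varepsilon\notin\mathcal L$, a contradiction. \qed

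\subsection{Removing the limit}
{\em Proof of Theorem \ref{Explicit}:} Let $\iota_1,\dots,\iota_r$ be the covering constructions sending $\tau^\phi$ to $\tau^\psi$. There is at least one, and there are finitely many. Indeed, each is determined by a holomorphic map $h:p(\psi)\to p(\phi)$ with $h^*\phi=(\deg h)\psi$. If $\T'=\T_{g',n'}$, the Riemann-Hurwitz formula gives $(2g-2+n/2)\deg h\le2g'-2+n'$, which bounds the degree. For a given degree, $h$ is determined by the image of one horizontal separatrix.

Let $\iota_l^\sharp$ be pullback of quadratic differentials, divided by the degree. It is a holomorphic isometric bundle map, and $d\iota_l^*\circ\iota_l^\sharp$ is the identity. For any holomorphic $f_1$ with $f_1\circ\tau^\phi=\tau^\psi$, the composition $df_1^*\circ\iota_l^\sharp$ is an endomorphism of norm at most $1$ of the cotangent space at $\tau^\phi(z)$. With $m=\dim_\C\T$, define a bounded holomorphic function on $\H$ by
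\[
\Pi_{f_1}(z)=\prod_{l=1}^r\Bigl(m-\operatorname{tr}\,(df_1^*\circ\iota_l^\sharp)_{\tau^\phi(z)}\Bigr).
\]
It vanishes identically if $f_1$ is one of the $\iota_l$.

Consider pairs of mapping classes $(\alpha,\beta)$ which act on $\tau^\phi$ and $\tau^\psi$ by the same M\"obius transformation $\gamma$. By Proposition \ref{Image}, both differentials are square-tiled, so these $\gamma$ form a lattice $\Gamma$ \cite{GJ}. The operation $f_1\mapsto\beta^{-1}f_1\alpha$ permutes the $\iota_l$. Therefore
\[
\Pi_{\beta^{-1}f_1\alpha}=\Pi_{f_1}\circ\gamma .
\]

At almost every $x\in\partial\H$, the function $\Pi_f$ has a nontangential limit $c$, and there are $\gamma_k\in\Gamma$ with $\gamma_k(i)\to x$ nontangentially. A subsequential limit $f_1$ of the corresponding maps $\beta_k^{-1}f\alpha_k$ satisfies $\Pi_{f_1}\equiv c$. Apply Proposition \ref{Linear} to $f_1$, choosing the $s_k$ so that all the numbers $s_kM$ are integers. The multi-twists then act by elements of $\Gamma$. So the resulting map $g$ also has $\Pi_g\equiv c$. By Proposition \ref{Isom} and Theorem \ref{BS}, $g$ is one of the $\iota_l$. Hence $c=0$.

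A bounded holomorphic function whose boundary values vanish almost everywhere is zero. So $\Pi_f\equiv0$, and for some $l$ the map $df^*\circ\iota_l^\sharp$ has trace $m$ at $X=p(\phi)$. Since its norm is at most $1$, all its eigenvalues equal $1$. Since its powers are bounded, it is the identity. By \eqref{Dual}, $f$ and $\iota_l$ agree on every Teichm\"uller disk through $X$. So $f=\iota_l$. \qed

\subsection{Genericity}
{\em Proof of Theorem \ref{Main}:} Rigidity is invariant under $\mathrm{GL}_2^+(\R)$ and the mapping class group. So the closure of the set of rigid differentials in the principal stratum over moduli space is closed and invariant. By \cite[Theorem 2.2]{EMM}, applied to holonomy covers, it is a finite union of submanifolds which are complex linear in period coordinates.

By the Appendix, there is a collapsible $\phi$, and we may take its heights to be rational. For small $\xi\in H(\phi)$, the differential with periods $[\phi]+\xi$ is collapsible. For a dense set of $\xi$ it is square-tiled, hence rigid. So one of the linear submanifolds contains an open piece of $[\phi]+H(\phi)$. It then has full dimension, and so it is the whole principal stratum. Thus rigid differentials are dense, and so are rigid pairs.

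Fix $X_0\in\T$, a target $\T'$, and a point $X_0'\in\T'$. For $k\ge1$, let $\mathcal F_k$ be the set of holomorphic maps $f:\T\to\T'$ such that $d(f(X_0),X_0')\le k$, and such that $f$ decreases the distance between two points of the closed $k$-ball about $X_0$ by at least $1/k$. The set $\mathcal F_k$ is compact. So the pairs $(X,Y)$ whose distance is preserved by some $f\in\mathcal F_k$ form a closed set. The complement of the set of rigid pairs is the union of these closed sets over all $k$ and the countably many $\T'$. So the rigid pairs form a $G_\delta$ set. \qed

{\em Proof of Corollary \ref{Cor}:} A holomorphic embedding cannot lower dimension. An isometric embedding of $\T$ into itself has open and closed image. So it is a biholomorphism, and Royden's theorem \cite{Ro,EK} applies. \qed

\section{Appendix: collapsible differentials exist}
\begin{Lemma}
If $3g-3+n\ge2$ and $(g,n)\ne(1,2),(2,0)$, there is a collapsible differential in $\Q(\T_{g,n})$.
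\end{Lemma}
{\em Proof:} Cut the surface into pieces as follows.
\begin{itemize}
\item If $g=0$, place a chain of $n-4$ once-punctured annuli between two twice-punctured disks.
\item If $g=1$, join two cuffs of a pair of pants by a chain of $n-2$ once-punctured annuli, and cap the third cuff with a twice-punctured disk.
\item If $g\ge2$, take a pants decomposition of the closed surface in which no pair of pants is glued to itself, and insert a chain of $n$ once-punctured annuli along one curve.
\end{itemize}
Give the curves lengths which are close to $1$, increasing along the chain, and otherwise generic.

As critical graph, take a theta graph in each pair of pants, and a segment joining the punctures in each disk. In an annulus with cuffs $\ell'<\ell$, take a loop of length $\ell'$ together with an edge of length $e=(\ell-\ell')/2$ ending at the puncture. Attaching cylinders gives a differential in the principal stratum with $3g-3+n$ cylinders. A boundary circle $\R/\ell\mathbb Z$ of a cylinder has one of four types:
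\begin{enumerate}
\item[(A)] it contains one zero (the short cuff of an annulus);
\item[(B)] it contains two zeros, at $0$ and $\theta$, where $\theta$ is close to $\ell/2$ but not equal to it (a cuff of a pair of pants);
\item[(C)] it contains a pole at $0$ and a zero at $\pm e$, and $[-e,e]$ is folded onto itself (the long cuff of an annulus);
\item[(D)] it contains two opposite poles, and the whole circle is folded (the cuff of a disk).
\end{enumerate}
A vertical leaf which hits a fold re-enters the same cylinder at the reflected point. At any other regular boundary point it passes to a different cylinder.

If one side of a cylinder has type (A), align its zero with any singularity on the other side. If both sides have type (B), align one pair of zeros. The other pair is then not aligned, because the lengths are generic and the two pairs of pants do not share all three cuffs. If one side has type (B) and the other has type (C) or (D), align the zero at $0$ with a pole. The leaf from $\theta$ then either leaves the cylinder at once, or returns at the regular point $-\theta$ and leaves there. In all these cases a leaf crosses at most twice in succession, and conditions (i) and (ii) hold.

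Since lengths increase along the chain, the only remaining case is a cylinder with sides (C) and (D). Align the point $e$ with a pole of the side (D), so that this side reflects $x$ to $2e-x$. The interval $[-e,e)$ is sent to $(e,3e]$, which contains no singularity and is not folded. So a leaf crosses at most four times in succession, and the aligned segment is the only vertical saddle connection. \qed

\begin{thebibliography}{99}
\bibitem{AANZ} P. Apisa, J. Aygun, D. Novikov and A. Zimmer, \textit{The converse of Kra's theorem}. arXiv:2611.35276 (2026).
\bibitem{Be} F. Benirschke, \textit{The boundary of linear subvarieties}. J. Eur. Math. Soc. 25 (2023).
\bibitem{BS} F. Benirschke and C. Serv\'an, \textit{Isometric embeddings of Teichm\"uller spaces are covering constructions}. Adv. Math. 452 (2024).
\bibitem{EK} C. Earle and I. Kra, \textit{On isometries between Teichm\"uller spaces}. Duke Math. J. 41 (1974), 583--591.
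\bibitem{EKK} C. Earle, I. Kra and S. Krushkal, \textit{Holomorphic motions and Teichm\"uller spaces}. Trans. Amer. Math. Soc. 343 (1994), 927--948.
\bibitem{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \textit{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}. Ann. of Math. 182 (2015), 673--721.
\bibitem{Ga} F. Gardiner, \textit{Measured foliations and the minimal norm property for quadratic differentials}. Acta Math. 152 (1984), 57--76.
\bibitem{Ge} D. Gekhtman, \textit{Asymptotics of the translation flow on holomorphic maps out of the poly-plane}. arXiv:1702.02177 (2017).
\bibitem{GM} D. Gekhtman and V. Markovic, \textit{Classifying complex geodesics for the Carath\'eodory metric on low-dimensional Teichm\"uller spaces}. J. Anal. Math. 140 (2020), 669--694.
\bibitem{GJ} E. Gutkin and C. Judge, \textit{Affine mappings of translation surfaces: geometry and arithmetic}. Duke Math. J. 103 (2000), 191--213.
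\bibitem{HM} J. Hubbard and H. Masur, \textit{Quadratic differentials and foliations}. Acta Math. 142 (1979), 221--274.
\bibitem{Ke} S. Kerckhoff, \textit{The asymptotic geometry of Teichm\"uller space}. Topology 19 (1980), 23--41.
\bibitem{Kr} I. Kra, \textit{The Carath\'eodory metric on abelian Teichm\"uller disks}. J. Anal. Math. 40 (1981), 129--143.
\bibitem{Le} L. Lempert, \textit{Holomorphic retracts and intrinsic metrics in convex domains}. Anal. Math. 8 (1982), 257--261.
\bibitem{LS} K. Lin and W. Su, \textit{The Carath\'eodory metric on Teichm\"uller space of genus two surface}. arXiv:2602.09751 (2026).
\bibitem{LM} Y. Lin and V. Markovic, \textit{Carath\'eodory metrics on Teichm\"uller spaces}. arXiv:2603.21037 (2026).
\bibitem{Mar} V. Markovic, \textit{Carath\'eodory's metrics on Teichm\"uller spaces and L-shaped pillowcases}. Duke Math. J. 167 (2018), 497--535.
\bibitem{Mas} H. Masur, \textit{On a class of geodesics in Teichm\"uller space}. Ann. of Math. 102 (1975), 205--221.
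\bibitem{Min} Y. Minsky, \textit{Teichm\"uller geodesics and ends of hyperbolic 3-manifolds}. Topology 32 (1993), 625--647.
\bibitem{MW} Y. Minsky and B. Weiss, \textit{Nondivergence of horocyclic flows on moduli space}. J. Reine Angew. Math. 552 (2002), 131--177.
\bibitem{Miy} H. Miyachi, \textit{Extremal length functions are log-plurisubharmonic}. In the Tradition of Ahlfors--Bers VII, Contemp. Math. 696 (2017).
\bibitem{Ro} H. Royden, \textit{Automorphisms and isometries of Teichm\"uller space}. Ann. of Math. Studies 66 (1971), 369--383.
\bibitem{SW} J. Smillie and B. Weiss, \textit{Minimal sets for flows on moduli space}. Israel J. Math. 142 (2004), 249--260.
\bibitem{St} K. Strebel, \textit{Quadratic Differentials}. Springer, Berlin (1984).
\end{thebibliography}
\end{document}
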